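# Anderson localization of sound in a bubbly liquid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the acoustic transmission problem in $\mathbb R^3$ for a liquid containing identical spherical gas bubbles, placed uniformly at random without overlap. We prove pure point spectrum, exponential decay of eigenfunctions and dynamical localization on all but an arbitrarily small fraction of Foldy's stop band above the Minnaert frequency. The result covers all concentrations from one bubble per cubic wavelength to close packing, up to an arbitrarily small power of the bubble radius at either end. The main new ingredient is a deterministic monotonicity: above the Minnaert frequency, dilating the bubble positions at fixed radius strictly lowers every eigenvalue.

## 1. Introduction

### 1.1 The model and the theorem

The liquid has density and bulk modulus $1$. Each bubble is a ball of radius $\varepsilon$, with density and bulk modulus
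$$\rho_1=\rho_*\varepsilon^2,\qquad k_1=k_*\varepsilon^2 ,$$
where $\rho_*,k_*>0$ are fixed. A set $X\subset\mathbb R^3$ of centres is *admissible* if the closed bubbles are disjoint.

Put $(\sigma,m)=(1/\rho_1,1/k_1)$ in the bubbles and $(\sigma,m)=(1,1)$ in the liquid. The pressure satisfies
$$m\,u_{tt}=\operatorname{div}(\sigma\nabla u).\tag{1.1}$$
Let $H=-m^{-1}\operatorname{div}\sigma\nabla$ be the self-adjoint operator on $L^2(\mathbb R^3,m\,dx)$ with form $q(u)=\int\sigma|\nabla u|^2$ on $H^1(\mathbb R^3)$. Its spectral parameter $E$ is the squared frequency.

The centres form a *hard-sphere process of activity $z$*. This means that for every bounded Borel set $U$, given $X\setminus U$, the set $X\cap U$ is a Poisson process of intensity $z$ on $U$, conditioned on $X$ being admissible. Such processes exist [17], and we use only this defining property. At small volume fraction, $z$ is approximately the number of bubbles per unit volume.

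The squared Minnaert frequency and the scattering length of one bubble are
$$E_M=\frac{3k_1}{\varepsilon^2}=3k_*,\qquad \ell(E)=\frac{\varepsilon E}{E-E_M}.$$
Foldy's effective medium approximation [11] replaces the mixture by the equation $\Delta u=\kappa(E)^2u$, where
$$\kappa(E)^2=4\pi z\,\ell(E)-E .$$
This quantity is positive on the *stop band* $E_M<E<E_M+4\pi\varepsilon z$.

**Theorem.** Fix $\rho_*,k_*>0$ and $0<\eta<1/2$. There is $\varepsilon_0>0$ with the following property. Suppose that
$$0<\varepsilon<\varepsilon_0,\qquad \varepsilon^{-3\eta}\le z\le\varepsilon^{-3+3\eta},$$
and let
$$I=\big[\,E_M+\varepsilon^{1-\eta}z^{1/3},\ \ E_M+(1-\eta)\,4\pi\varepsilon z\,\big].$$

**(a)** Almost surely, $\operatorname{spec}H=[0,\infty)$ and the spectrum in $I$ is pure point. In particular, the eigenvalues are dense in $I$.

**(b)** Almost surely, every eigenfunction $u$ with eigenvalue $E\in I$ satisfies
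$$|u(x)|\le C_u\,e^{-(1-\eta)\kappa(E)|x|}.$$

**(c)** For every $p\ge0$ and every ball $K$,
$$\mathbb E\,\sup_{|f|\le1}\big\|(1+|x|)^p f(H)1_I(H)1_K\big\|^2<\infty ,$$
where the supremum is over Borel functions. If $u$ solves (1.1) with initial data $1_I(H)u_0$ and $1_I(H)u_1$, where $u_0,u_1\in L^2$ are fixed and compactly supported, then
$$\mathbb E\,\sup_{t\in\mathbb R}\int|x|^p\big(m|u_t|^2+\sigma|\nabla u|^2\big)\,dx<\infty .$$

The interval $I$ omits at most a fraction $\eta+\varepsilon^\eta$ of the stop band. The theorem concerns the exact infinite medium at each fixed $\varepsilon<\varepsilon_0$. We make no claim about the spectral type outside $I$.

### 1.2 Previous results and what is new

Localization by internal resonances was predicted by Sornette and Souillard [21]; see also [20]. Ye and Alvarez [24] found numerically that identical, randomly placed bubbles localize sound just above the Minnaert frequency. For resonant point scatterers, Skipetrov and Sokolov [19] found numerically that localization requires a number density above about $0.08\,k^3$, where $k$ is the resonant wave number. Our condition $z\ge\varepsilon^{-3\eta}$ matches this threshold up to an arbitrarily small power of $\varepsilon$.

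The closest rigorous results are the following.

* Figotin and Klein [10] proved localization of acoustic waves for random perturbations of a periodic medium, inside a gap of that periodic medium. See also Combes, Hislop and Tip [6].
* Capoferri and Täufer [5] proved band-edge localization for high-contrast inclusions centred on a lattice, with random radii and Lipschitz-regularized interfaces.
* Ammari, Fu, Jing, Qiu and Uhlmann [2], following [1], proved spectral and dynamical localization for the discrete capacitance model of a periodic crystal of Minnaert resonators with random material parameters. They leave open the transfer to the transmission problem.
* Ammari and Zhang [3] justified the effective medium near the Minnaert frequency for a bounded cloud, under conditions on the configuration. This does not determine the spectral type of an infinite medium.
* For purely positional disorder, localization is known for Schrödinger operators with Poisson potentials [13] and random displacements [16]. The Poisson proof uses the quantitative unique continuation method of Bourgain and Kenig [4], which does not apply directly to a discontinuous leading coefficient.

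To our knowledge, the Theorem is the first proof of the predicted localization in a bubbly liquid. It treats the full transmission problem with sharp interfaces. There is no lattice or periodic background, and only the positions are random. It also gives Foldy's decay rate, up to the factor $1-\eta$, as a bound for every eigenfunction in $I$.

### 1.3 The idea

We start from the mechanism that Senapati and Sini [18] use for an inverse problem. In the scaling above, a bubble acts on the field through one scalar, the flux through its boundary. This flux obeys an oscillator equation with the Minnaert frequency. By moving the bubble, they read off the field at its position.

Lemma 1 is a time-harmonic form of that reduction, which we prove directly. We then move all the bubbles at once, by a dilation. The resulting shift of an eigenvalue reads off the square of the eigenfunction at each bubble, with a weight close to
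$$\frac{E}{E_M}\Big(\frac{E}{E_M}-1\Big).$$
Above the Minnaert frequency this weight is positive, and so are all the other terms (Lemma 2). This gives a Wegner estimate without unique continuation.

Dilations of a Poisson cloud were used by Sznitman [22] to prove deconcentration of the lowest eigenvalue among Dirichlet obstacles. In Section 5 we spread a scattering length over a larger sphere, in the spirit of Dyson [9]. Section 6 follows the multiscale scheme of Fröhlich–Spencer [12] and von Dreifus–Klein [8]. We give it in full because our process has no finite range of dependence and our Wegner estimate has a nonstandard form.

## 2. Conventions

Constants $C,c>0$ depend only on $\rho_*,k_*,\eta$. The symbol $o(1)$ denotes a quantity that tends to $0$ with $\varepsilon$, uniformly in all other variables. We always take $\varepsilon$ sufficiently small.

**Units.** Fix $E_0\in I$. We prove localization on an open interval $J\ni E_0$, with $\varepsilon_0$ independent of $E_0$. Finitely many such intervals cover $I$.

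Put $\xi=(4\pi z\ell(E_0))^{-1/2}$. The hypotheses give
$$\xi^2E_0=\frac{E_0-E_M}{4\pi\varepsilon z}\le1-\eta,\qquad z^{1/3}\ell(E_0)=\varepsilon z^{1/3}\Big(1+\frac{E_M}{E_0-E_M}\Big)\le C\varepsilon^\eta .$$
In particular $\xi\le C$.

From now on we measure lengths in units of $\xi$. This leaves $\rho_1$ and $k_1$ unchanged. It multiplies spectral parameters by $\xi^2$ and the activity by $\xi^3$, and the radius becomes $a=\varepsilon/\xi$. We keep the other letters for the rescaled quantities, so that
$$E_M=3k_1/a^2,\qquad \ell(E)=aE/(E-E_M).$$
Write $\ell=\ell(E_0)$. Since $z\ell^3$ is scale invariant, we have
$$4\pi z\ell=1,\qquad c\varepsilon\le a\le\ell\le\varepsilon^\eta,\qquad 3k_1\le E_M<E_0\le1-\eta .\tag{2.1}$$

Set
$$J=\{E:|E-E_0|<\varepsilon E_0\},\qquad J^+=\{E:|E-E_0|\le2\varepsilon E_0\}\subset[k_1,1].$$
For $E\in J^+$,
$$1-\frac{E_M}{E}=\frac a\ell+O(\varepsilon)=\frac a\ell\,(1+O(\ell)).\tag{2.2}$$
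Consequently $\kappa(E)=\kappa_0+o(1)$ on $J^+$, where $\kappa_0=\sqrt{1-E_0}\in[\sqrt\eta,1]$.

**Solutions.** We write $\|u\|_U^2=\int_U m|u|^2$. Norms marked $L^p$ are unweighted. An *$E$-solution* in an open set $U$ is a real weak solution $u\in H^1(U)$ of $-\operatorname{div}(\sigma\nabla u)=Emu$. Solutions are smooth up to each bubble surface from either side. Note that
$$1\le\sigma\le Cm,\qquad 1\le m\le1/k_1 .$$

**Counting.** For $L\ge1$, a ball of radius at most $L+6$ contains at most $C(L/\varepsilon)^3$ centres. With any admissible set of bubbles, the Dirichlet problem in such a ball has at most $C(L/\varepsilon)^3$ eigenvalues in $[0,1]$. The latter follows by min–max comparison with $-k_1\Delta$.

**Conditional laws.** Let $\mathbb P_U$ be the conditional law given $X\setminus U$. A deterministic bound on $\mathbb P_U(A)$ also bounds $\mathbb P(A)$, and bounds $\mathbb P_{U'}(A)$ for $U'\supset U$. For a Borel set $S\subset(0,\infty)$,
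$$\mathbb P_U\big(\exists\,y,y'\in X\cap U:\ |y-y'|\in S\big)\le z^2\,|U|\,\big|\{v\in\mathbb R^3:|v|\in S\}\big|.\tag{2.3}$$
To see this, apply the Mecke formula to the expected number of such pairs. Adding two points to a configuration can only destroy admissibility, so the conditioning contributes a factor at most $1$.

## 3. One bubble

Put $r=\ell^{4/5}$. We write $\operatorname{av}_S$ for the average over $S$.

**Lemma 1.** Let $E\in J^+$ and let $B=B(y,a)$ be a bubble.

(i) Let $u$ be an $E$-solution near $\overline B$. Expand $u|_{\partial B}=\sum_{n\ge0}u_n$ in spherical harmonics of degree $n$. The radial derivative on the liquid side satisfies $a\,\partial_\nu u=\sum b_nu_n$, where
$$b_0<-1,\qquad 1+\frac1{b_0}=(1+o(1))\frac a\ell,\qquad b_n\ge n+1\quad(n\ge1).\tag{3.1}$$
Moreover, $\int_Bu^2\le2a\int_{\partial B}u^2$.

(ii) Suppose that $\overline{B(y,r)}$ meets no other closed bubble and that $u$ is an $E$-solution near it. With $M=z^{-1}\operatorname{av}_{\partial B(y,r)}u^2$,
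$$\int_{B(y,r)}\big(\sigma|\nabla u|^2-Emu^2\big)\ge(1-o(1))M,\qquad \|u\|^2_{B(y,r)}\le C\varepsilon^{-4}M.\tag{3.2}$$

*Proof.* (i) Let $w=a^2E\rho_1/k_1=O(a^2)$. Inside $B$, the radial factor of degree $n$ is
$$f_n(\varrho)=\Big(\frac\varrho a\Big)^n\frac{F_n(w\varrho^2/a^2)}{F_n(w)},\qquad F_n(w)=\sum_{j\ge0}\frac{(-w/2)^j}{j!\,\prod_{i=1}^j(2n+2i+1)}.$$
Thus $|f_n|\le2$ on $[0,a]$, which gives the bound on $\int_B u^2$.

Continuity of $\sigma\partial_\nu u$ gives, uniformly in $n$,
$$b_n=\frac1{\rho_1}\Big(n-\frac w{2n+3}+O(w^2)\Big).$$
For $n\ge1$ this is at least $n+1$. For $n=0$ it equals $-(E/E_M)(1+O(a^2))$, so (2.2) gives the formula for $1+1/b_0$. Since $b_0<0$ and $1+1/b_0>0$, we have $b_0<-1$.

(ii) Continue $f_n$ to $[a,r]$ as the radial factor of a solution. For $n\ge1$, the function $\beta=\varrho f_n'/f_n$ satisfies
$$\varrho\beta'=n(n+1)-E\varrho^2-\beta-\beta^2,\qquad \beta(a+)=b_n\ge2 .$$
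The right side is positive when $\beta=1/2$. Hence $\beta>1/2$ on $[a,r]$, and $f_n$ is positive and increasing there. In particular,
$$f_n'(r)/f_n(r)\ge1/(2r)\ge\ell/r^2 .$$

For $n=0$, put
$$g(\varrho)=\frac{\varrho f_0(\varrho)}{1+b_0},\qquad \ell'=\frac a{1+1/b_0}=(1+o(1))\ell .$$
Then $g''=-Eg$ on $(a,r)$, with $g(a)=a-\ell'$ and $g'(a+)=1$. Therefore $g=\varrho-\ell'+O(r^3)$ and $g'=1+O(r^2)$ on $[a,r]$. Since $r^3=o(\ell)$ and $\ell=o(r)$,
$$\frac{f_0'(r)}{f_0(r)}=\frac{rg'(r)-g(r)}{r\,g(r)}=(1+o(1))\frac\ell{r^2}.$$

By Green's formula, the first integral in (3.2) equals $\int_{\partial B(y,r)}u\,\partial_\nu u$. Summing over harmonics and using $4\pi\ell=1/z$ proves the first inequality.

The same formulas show that $|f_n(\varrho)|\le Ca^{-1}|f_n(r)|$ for all $n$ and all $\varrho\le r$. Hence
$$\|u\|^2_{B(y,r)}\le Ck_1^{-1}a^{-2}r^3\operatorname{av}_{\partial B(y,r)}u^2\le C\varepsilon^{-4}M.\qquad\blacksquare$$

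## 4. Dilation and the Wegner estimate

The next lemma needs no lower bound on the gaps between bubbles.

**Lemma 2.** Let $Y$ be a finite set and let $R>0$. Let $S\subset(1,2)$ be an open interval such that, for $s\in S$, the closed balls $\overline{B(sy,a)}$, $y\in Y$, are disjoint and lie in $B(0,sR)$. Let $\lambda_i(s)$ be the $i$-th Dirichlet eigenvalue in $B(0,sR)$ with these bubbles.

Then $\lambda_i$ is locally Lipschitz, and
$$s\lambda_i'(s)\le-k_1\quad\text{for a.e. }s\text{ with }\lambda_i(s)\in J^+.\tag{4.1}$$
If $[E-\delta,E+\delta]\subset J^+$, then
$$\big|\{s\in S:|\lambda_i(s)-E|<\delta\}\big|\le4\delta/k_1.\tag{4.2}$$

*Proof.* Fix $s_0\in S$ and put $\Omega=B(0,s_0R)$. Let $\mu_i(t)$ be the eigenvalues in $\Omega$ with centres $s_0Y$, radius $(1+t)a$ and unchanged $\rho_1,k_1$. By scaling,
$$\lambda_i(s)=(1+t)^2\mu_i(t),\qquad 1+t=s_0/s .\tag{4.3}$$

Choose $V\in C_c^\infty(\Omega;\mathbb R^3)$ equal to $x-y$ near the closed bubble with centre $y$, for each $y\in s_0Y$. Pull back by $\Phi_t=\mathrm{id}+tV$. The energy and mass forms become
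$$\int\sigma\,|(D\Phi_t)^{-T}\nabla u|^2\det D\Phi_t,\qquad \int m|u|^2\det D\Phi_t$$
on the fixed space $H^1_0(\Omega)$. Conjugating by the smooth function $(\det D\Phi_t)^{1/2}$ gives a self-adjoint analytic family of type (B) with compact resolvent.

By [15, Ch. VII], the eigenvalues are locally given by analytic branches $\mu(t)$. The ordered eigenvalues are therefore locally Lipschitz and piecewise analytic. Each branch satisfies
$$\mu'(0)=\int_\Omega\Big[\big(\sigma|\nabla u|^2-\mu m|u|^2\big)\operatorname{div}V-2\sigma\operatorname{Re}\big(\nabla\bar u\cdot DV\,\nabla u\big)\Big]\tag{4.4}$$
for some normalized eigenfunction $u$ with eigenvalue $\mu=\mu(0)$. By (4.3), we must show that $2\mu+\mu'(0)\ge k_1\|u\|^2_\Omega$ when $\mu\in J^+$. Treating real and imaginary parts separately, we may take $u$ real.

In the liquid, the integrand of (4.4) equals
$$\operatorname{div}\big[(|\nabla u|^2-\mu u^2)V-2(V\cdot\nabla u)\nabla u\big].$$
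On the surface of a bubble $B$ we have $V=a\nu$, where $\nu$ points into the liquid. The liquid therefore contributes
$$\sum_B a\int_{\partial B}\big((\partial_\nu u)^2-|\nabla_{\rm tan}u|^2+\mu u^2\big),$$
with derivatives taken on the liquid side.

Inside $B$ the integrand is $\sigma|\nabla u|^2-3\mu mu^2$. Adding the part $2\mu\int_Bmu^2$ of the term $2\mu=2\mu\|u\|_\Omega^2$ gives
$$\int_B(\sigma|\nabla u|^2-\mu mu^2)=\int_{\partial B}u\,\partial_\nu u .$$

Expanding in spherical harmonics, we obtain the exact identity
$$2\mu+\mu'(0)=2\mu\int_{\rm liquid}u^2+\frac1a\sum_B\sum_{n\ge0}\Big(b_n^2+b_n-n(n+1)+\mu a^2\Big)\int_{\partial B}u_n^2 .\tag{4.5}$$
By (3.1),
$$b_0^2+b_0=b_0^2\Big(1+\frac1{b_0}\Big)\ge\frac a{2\ell}\ge a,$$
and for $n\ge1$,
$$b_n^2+b_n-n(n+1)=(b_n-n)(b_n+n+1)\ge1\ge a .$$
Each bubble thus contributes at least $\int_{\partial B}u^2\ge\int_Bu^2=k_1\|u\|_B^2$. Since $2\mu\ge k_1$, this proves (4.1).

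For (4.2), truncate $\lambda_i$ to $[E-\delta,E+\delta]$. The truncated function is nonincreasing and has total variation at most $2\delta$. Its derivative is at most $-k_1/2$ almost everywhere on the set in (4.2). $\blacksquare$

Lemma 2 moves the outer boundary together with the bubbles. We therefore call an energy resonant only if it is resonant for a whole range of outer radii.

Let $H_{x,R}$ be the Dirichlet operator in $B(x,R)$ in which only the bubbles with centres in $B(x,R-a)$ are kept. For $L\ge1$, define
$$d_{x,L}(E)=\sup_{L+1<R<L+2}\operatorname{dist}(E,\operatorname{spec}H_{x,R}).$$
This function is $1$-Lipschitz in $E$ and depends only on $X\cap B(x,L+2)$. The eigenvalues are left-continuous in $R$, so rational $R$ suffice and $d_{x,L}$ is measurable.

**Proposition 3 (Wegner estimate).** Let $L\ge1$ and $U=B(x,L+6)$. If $[E-\delta,E+\delta]\subset J^+$, then
$$\mathbb P_U\big(d_{x,L}(E)<\delta\big)\le C(L/\varepsilon)^8\sqrt\delta .$$

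*Proof.* Take $x=0$ and put $\tau=\sqrt\delta$. We may assume $\tau\le c/L$ with $c$ small, since otherwise the bound is trivial. Let $A$ be the event $d_{0,L}(E)<\delta$, regarded as a condition on the points in $B(0,L+2)$. Let $N\le C(L/\varepsilon)^3$ bound both counts in Section 2.

*Step 1: a fixed configuration.* Let $1<s<1+\tau$. If $sX\in A$, then the operator $H_{0,s(L+1)}$ built from $sX$ has an eigenvalue within distance less than $\delta$ of $E$.

This operator keeps the centres $sy$ with $|y|<L+1-a/s$. The set of such $y$ increases with $s$. Apart from endpoints, the range of $s$ therefore splits into at most $N+1$ intervals on which this set is constant. Apply (4.2) on each interval to each of the first $N$ eigenvalues. This gives
$$\big|\{s\in(1,1+\tau):sX\in A\}\big|\le4N(N+1)\delta/k_1\le C(L/\varepsilon)^8\delta.\tag{4.6}$$

*Step 2: the law is almost dilation invariant.* Choose a smooth function $0\le\chi\le1$, equal to $1$ on $B(0,L+3)$ and supported in $B(0,L+4)$, with $|\nabla\chi|\le2$. Put
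$$Ty=y+(s-1)\chi(y)y .$$
Then $\|DT-\mathrm{Id}\|\le\theta:=CL\tau\le1/2$. So $T$ is a diffeomorphism that maps $U$ onto itself and fixes its complement. Since $|Ty|\ge|y|$, the sets $TX$ and $sX$ agree in $B(0,L+2)$.

Under $\mathbb P_U$, the $n$-point part of the law is $Z^{-1}(z^n/n!)\,1_{\rm admissible}\,dy_1\cdots dy_n$. Change variables by $T$ in each coordinate and use $\det DT^{-1}\ge(1+\theta)^{-3}$. We get
$$\mathbb P_U(sX\in A)\ge(1+\theta)^{-3N}\,\mathbb P_U\big(X\in A,\ T^{-1}X\text{ is admissible}\big).$$

If $X$ is admissible and $T^{-1}X$ is not, then two points of $X\cap U$ have distance in $(2a,2a(1+\theta)]$. By (2.3) and (2.1), this has probability at most $Cz^2L^3a^3\theta\le CL^3\theta$. Hence
$$\mathbb P_U(X\in A)\le\mathbb P_U(sX\in A)+C(L/\varepsilon)^4\tau .$$

Average over $s\in(1,1+\tau)$ and use (4.6). This gives $\mathbb P_U(X\in A)\le C(L/\varepsilon)^8(\delta/\tau+\tau)$. $\blacksquare$

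## 5. The initial scale

Call the ball $B(x,L)$ *$(E,\gamma)$-good* if every $E$-solution in it satisfies
$$\|u\|_{B(x,1)}\le e^{-\gamma L}\|u\|_{B(x,L)} .$$
Put
$$L_0=\ell^{-1/400},\qquad \gamma_0=(1-\eta/3)\kappa_0 .$$
By (2.1), $L_0\to\infty$ as $\varepsilon\to0$, and
$$\varepsilon^{-1}\le L_0^{400/\eta}.\tag{5.1}$$

**Proposition 4.** For every $x$ there is an event $\mathcal A(x)$, determined by $X\cap B(x,L_0)$, such that
$$\mathbb P_{B(x,L_0+6)}(\mathcal A(x))\le L_0^{-50}.$$
Outside $\mathcal A(x)$, the ball $B(x,L_0)$ is $(E,\gamma_0)$-good for every $E\in J$.

*Proof.* Take $x=0$. In addition to $r=\ell^{4/5}$, put
$$r'=\ell^{3/4},\qquad h=\ell^{3/10},\qquad n_0=\lceil(1-\ell^{1/40})zh^3\rceil .$$
Partition space into cubes of side $h$. Let $\mathcal A(0)$ be the event that at least one of the following conditions fails.

* **(R1)** Distinct points of $X\cap B(0,L_0)$ are more than $2r'$ apart.
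* **(R2)** Every cube contained in $B(0,L_0-1)$ contains at least $n_0$ points of $X$.

*Step 1: probability.* By (2.3), (R1) fails with conditional probability at most
$$Cz^2L_0^3r'^3\le CL_0^3\ell^{1/4}=CL_0^{-97}.$$

Let $U=B(0,L_0+6)$. Given $X\setminus U$, the set $X\cap U$ is a Poisson process on a subset of $U$ containing $B(0,L_0)$, conditioned to have no pair within distance $2a$. The conditioning event has probability at least $1-Cz^2L_0^3a^3\ge1/2$.

We have $zh^3=\ell^{-1/10}/(4\pi)$. The Poisson lower tail bound therefore shows that (R2) fails with conditional probability at most $CL_0^3h^{-3}\exp(-c\ell^{-1/20})$. This proves the probability estimate.

*Step 2: a sampling inequality.* Assume (R1) and (R2). Put $Y=X\cap B(0,L_0-1)$ and
$$B_y=B(y,r),\qquad \Omega=B(0,L_0)\setminus\bigcup_{y\in Y}\overline{B_y}.$$
For real $v\in H^1$ supported in $B(0,L_0-2)$, define
$$G=\int_\Omega|\nabla v|^2,\qquad \Sigma=z^{-1}\sum_{y\in Y}\operatorname{av}_{\partial B_y}v^2 .$$
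We claim that
$$\int_\Omega v^2\le(1+o(1))\,\Sigma+o(1)\,G.\tag{5.2}$$

Replace $v$ in each $B_y$ by the harmonic function with the same boundary values, and call the result $\tilde v$. The annuli $B(y,2r)\setminus\overline{B_y}$ are disjoint and lie in $\Omega$. The scale-invariant extension estimate from an annulus to the inner ball gives $\|\nabla\tilde v\|^2_{L^2}\le CG$.

Let $Q$ be a cube meeting the support of $\tilde v$. It is contained in $B(0,L_0-1)$. Let $v_Q$ be the mean of $\tilde v$ on $Q$, and let $3Q$ be the concentric cube of side $3h$. For $y\in Y\cap Q$, the mean value property, Hölder's inequality and the Sobolev–Poincaré inequality give
$$|\operatorname{av}_{\partial B_y}v-v_Q|=|\operatorname{av}_{B_y}\tilde v-v_Q|\le Cr^{-1/2}\|\tilde v-v_Q\|_{L^6(3Q)}\le Cr^{-1/2}\|\nabla\tilde v\|_{L^2(3Q)} .$$

Select exactly $n_0$ points in each such cube. The triangle inequality for sums of squares yields
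$$\Big(h^3\sum_Qv_Q^2\Big)^{1/2}\le\Big(\frac{zh^3}{n_0}\,\Sigma\Big)^{1/2}+C\Big(\frac{h^3}r\,G\Big)^{1/2}.$$
By Poincaré's inequality, $\|\tilde v\|_{L^2}$ exceeds the left side by at most $ChG^{1/2}$. Since $zh^3/n_0\le1+o(1)$ and $h^3/r=\ell^{1/10}$, (5.2) follows.

*Step 3: a weight that is constant near each bubble.* Put $\bar\gamma=(1-\eta/4)\kappa_0$. Let $\psi_0(x)=e^{-\bar\gamma|x|}\zeta(|x|)$, where $\zeta$ equals $1$ on $[0,L_0-4]$, vanishes on $[L_0-3,\infty)$, and is linear in between.

Let $\Pi$ be the identity outside the disjoint balls $B(y,r')$, $y\in Y$. Inside them, set
$$\Pi(y+\varrho e)=y+r'\,\frac{(\varrho-r)_+}{r'-r}\,e,\qquad |e|=1 .$$
This map collapses each $B_y$ to its centre and moves points by at most $r$. Its Lipschitz constant is $1+o(1)$.

The function $\psi=\psi_0\circ\Pi$ is constant on each $B_y$, is supported in $B(0,L_0-2)$, and is at least $e^{-2}$ on $B(0,1)$. Almost everywhere,
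$$|\nabla\psi|^2\le(1+o(1))\,\bar\gamma^2\psi^2+Ce^{-2\bar\gamma L_0}.\tag{5.3}$$

*Step 4: decay.* Let $E\in J$, let $u$ be an $E$-solution in $B(0,L_0)$, and put $v=\psi u$. Testing the equation with $\psi^2u$ gives
$$\int\big(\sigma|\nabla v|^2-Emv^2\big)=\int\sigma|\nabla\psi|^2u^2 .$$
On $\Omega\cap\operatorname{supp}\psi$ we have $\sigma=m=1$. On each $B_y$ the function $v$ is a constant multiple of $u$, so Lemma 1(ii) applies. Together with (5.3), this gives
$$G+(1-o(1))\Sigma\le\big(E+\bar\gamma^2+o(1)\big)\int_\Omega v^2+Ce^{-2\bar\gamma L_0}\|u\|^2_{B(0,L_0)} .$$

Now $E+\bar\gamma^2\le1-\eta^2/4+\varepsilon$. By (5.2), the first term on the right can be absorbed, and
$$G+\Sigma\le Ce^{-2\bar\gamma L_0}\|u\|^2_{B(0,L_0)} .$$
By (5.2) and the second inequality of (3.2), $\|v\|^2_{B(0,L_0)}\le C\varepsilon^{-4}(G+\Sigma)$. Hence
$$\|u\|_{B(0,1)}\le C\varepsilon^{-2}e^{-\bar\gamma L_0}\|u\|_{B(0,L_0)} .$$
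Since $\bar\gamma-\gamma_0\ge c$, (5.1) shows that the factor on the right is at most $e^{-\gamma_0L_0}$. $\blacksquare$

## 6. Multiscale analysis

**Lemma 5.** Let $E\in J$ and $0<\delta\le1$, and suppose that $d_{x,L}(E)\ge\delta$. For every $E$-solution $u$ in $B(x,L)$ and every $1\le R\le L-3$,
$$\|u\|_{B(x,R)}\le C\delta^{-1}\|u\|_{B(x,R+3)\setminus B(x,R)} .$$

*Proof.* Let $W$ be the shell on the right. Choose $R'\in(L+1,L+2)$ with $\operatorname{dist}(E,\operatorname{spec}H_{x,R'})\ge\delta/2$. The coefficients of $H_{x,R'}$ agree with those of $H$ on $B(x,L)$. Below, $q$, the inner product and unlabelled norms are those of $H_{x,R'}$.

Let $\chi$ be a $1$-Lipschitz cutoff equal to $1$ on $B(x,R+1)$ and to $0$ outside $B(x,R+2)$. Since $\sigma\le Cm$ and $E\le1$, Caccioppoli's inequality gives
$$\int_{\operatorname{supp}\nabla\chi}\sigma|\nabla u|^2\le C\|u\|_W^2 .$$

Put $\varphi=(H_{x,R'}-E)^{-1}\chi u$. Then $\|\varphi\|+q(\varphi)^{1/2}\le C\delta^{-1}\|\chi u\|$. Testing the equation for $u$ with $\chi\varphi$, we find
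$$\|\chi u\|^2=q(\chi u,\varphi)-E\langle\chi u,\varphi\rangle=\int\sigma\nabla\chi\cdot(u\nabla\varphi-\varphi\nabla u)\le C\delta^{-1}\|u\|_W\|\chi u\| .\qquad\blacksquare$$

Define
$$L_{k+1}=L_k^{3/2},\qquad \gamma_{k+1}=\gamma_k-30L_k^{-1/2},\qquad U_k(x)=B(x,L_k+6).$$
For small $\varepsilon$, every $\gamma_k$ is at least
$$\gamma:=(1-\eta/2)\kappa_0 .$$

**Proposition 6.** Let $k\ge0$, and let $x,y\in\mathbb Z^3$ satisfy $|x-y|>3L_k$. Put $U=U_k(x)\cup U_k(y)$. There is an event $\mathcal B_k(x,y)$, determined by $X\cap U$, with the following properties.

1. $\mathbb P_U(\mathcal B_k(x,y))\le L_k^{-50-k}$.
2. Outside $\mathcal B_k(x,y)$, for every $E\in J$, at least one of $B(x,L_k)$ and $B(y,L_k)$ is $(E,\gamma_k)$-good.

*Proof.* For $k=0$, take $\mathcal B_0(x,y)=\mathcal A(x)$. Assume the statement for $k$, and write $L=L_k$, $L'=L_{k+1}$ and $\delta=e^{-\sqrt L}$. For $|x-y|>3L'$, let $\mathcal B_{k+1}(x,y)$ be the union of two events.

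* **Event $\mathcal M$.** One of $B(x,L'-L)$ and $B(y,L'-L)$ contains lattice points $w_1,\dots,w_4$, pairwise more than $3L$ apart, such that both $\mathcal B_k(w_1,w_2)$ and $\mathcal B_k(w_3,w_4)$ occur.
* **Event $\mathcal R$.** The operator $H_{x,L'+3/2}$ has an eigenvalue $E'$ with $\operatorname{dist}(E',J)<\delta$ and $d_{y,L'}(E')<2\delta$.

Both are determined by the points in $U'=U_{k+1}(x)\cup U_{k+1}(y)$.

*Property 1.* The four balls $U_k(w_i)$ are disjoint and lie in $U'$. Conditioning on the points outside $U_k(w_1)\cup U_k(w_2)$ determines $\mathcal B_k(w_3,w_4)$. Applying the induction hypothesis twice and summing over the choices of the $w_i$ gives
$$\mathbb P_{U'}(\mathcal M)\le CL'^{12}L^{-100-2k}=CL^{-82-2k}.$$

For $\mathcal R$, condition on the points outside $U_{k+1}(y)$. This fixes the at most $C(L'/\varepsilon)^3$ candidates $E'$. By (2.1) and (5.1), $3\delta\le\varepsilon E_0$, so Proposition 3 applies to each candidate with width $2\delta$. Therefore
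$$\mathbb P_{U'}(\mathcal R)\le C(L'/\varepsilon)^{11}e^{-\sqrt L/2}.$$

Using (5.1) and $k\le\log L$, the sum of these two bounds is at most $L^{-\frac32(51+k)}=L'^{-51-k}$. This holds for all $k$ once $L_0$ is large.

*Property 2.* Suppose that neither event occurs, and fix $E\in J$. If both $d_{x,L'}(E)$ and $d_{y,L'}(E)$ were less than $\delta$, then $\mathcal R$ would occur, because $d_{y,L'}$ is $1$-Lipschitz. So one of the two centres, which we call $x$, satisfies $d_{x,L'}(E)\ge\delta$.

Call $w\in\mathbb Z^3\cap B(x,L'-L)$ *bad* if $B(w,L)$ is not $(E,\gamma_k)$-good. Four bad points pairwise more than $3L$ apart would force $\mathcal M$. Hence all bad points lie within distance $3L$ of at most three points.

Let $u$ be an $E$-solution in $B(x,L')$, and put
$$F(R)=\|u\|_{B(x,R)},\qquad R_j=1+j(L+4).$$
There are at least $L'/(L+4)-2$ indices $j\ge0$ with $R_{j+1}\le L'$. For such a $j$, cover the shell $B(x,R_j+3)\setminus B(x,R_j)$ by at most $CL'^3$ unit balls, with lattice centres $w$ satisfying $R_j-1<|w-x|<R_j+4$.

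For all but at most $21$ indices $j$, none of these centres is bad. Since $B(w,L)\subset B(x,R_{j+1})$, Lemma 5 then gives
$$F(R_j)\le C\delta^{-1}L'^3e^{-\gamma_kL}F(R_{j+1})\le e^{-\gamma_kL+2\sqrt L}F(R_{j+1}).$$
For the remaining indices we use $F(R_j)\le F(R_{j+1})$. Finally,
$$(\gamma_kL-2\sqrt L)\Big(\frac{L'}{L+4}-23\Big)\ge L'(\gamma_k-2L^{-1/2})(1-24L^{-1/2})\ge\gamma_{k+1}L' .$$
Thus $F(1)\le e^{-\gamma_{k+1}L'}F(L')$, as required. $\blacksquare$

## 7. Proof of the Theorem

From here on, constants may depend on $\varepsilon$, $z$ and $E_0$.

**The spectrum.** Fix $R$ and take infinitely many disjoint balls of radius $R$. Given the points outside one of them, that ball contains no centre with probability at least $e^{-z|B(0,R)|}$. So almost surely the liquid contains arbitrarily large balls. Plane waves cut off inside these balls form Weyl sequences for every $E\ge0$. Since $H\ge0$, we have $\operatorname{spec}H=[0,\infty)$.

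**Proof of (c).** Let $\chi_x=1_{B(x,1)}$. For $x,y\in\mathbb Z^3$, put
$$Q(x,y)=\sup\big\{\|\chi_xf(H)\chi_y\|:\ f\text{ Borel},\ |f|\le1_J\big\}\le1 .$$
The total variation of a complex measure on the open interval $J$ can be computed with test functions in $C_c(J)$. So the supremum is unchanged if we restrict it to a suitable countable subset of $C_c(J)$. In particular, $Q$ is measurable.

Let $H^{(R)}$ be the Dirichlet restriction of $H$ to $B(0,R)$, with the coefficients unchanged. Let $\varphi_i$ be real orthonormal eigenfunctions of $H^{(R)}$, with eigenvalues $E_i$. The Nash estimate [7, §2.4] bounds the heat kernel of $H^{(R)}$ at time $1$ in terms of the upper and lower bounds of $\sigma$ and $m$ only. Hence, uniformly in $R$ and $X$,
$$\sum_{E_i\le1}|\varphi_i|^2\le C\quad\text{a.e.}$$

Suppose that $|x-y|>3L_k$ and that $\mathcal B_k(x,y)$ does not occur. Take $R$ so large that $B(0,R)$ contains $B(x,L_k)$ and $B(y,L_k)$. For $|f|\le1_J$, Proposition 6 gives
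$$\begin{aligned}\|\chi_xf(H^{(R)})\chi_y\|&\le\sum_{E_i\in J}\|\varphi_i\|_{B(x,1)}\|\varphi_i\|_{B(y,1)}\\&\le e^{-\gamma L_k}\sum_{E_i\in J}\|\varphi_i\|_{B(x,L_k)}\|\varphi_i\|_{B(y,L_k)}\le CL_k^3e^{-\gamma L_k}.\end{aligned}$$

The union of the spaces $H^1_0(B(0,R))$ is dense in $H^1(\mathbb R^3)$. So $(H^{(R)}+1)^{-1}$, extended by zero, converges strongly to $(H+1)^{-1}$. It follows that $f(H^{(R)})\to f(H)$ strongly for $f\in C_c(J)$, and the bound above also holds for $Q(x,y)$.

Choosing $k$ with $3L_k<|x-y|\le3L_{k+1}$, we obtain
$$\mathbb E\,Q(x,y)\le CL_k^3e^{-\gamma L_k}+L_k^{-50-k}.$$
This decays faster than every power of $|x-y|$. Since $Q^2\le Q$,
$$\mathbb E\sup_{|f|\le1_J}\big\|(1+|\cdot|)^pf(H)\chi_y\big\|^2\le C_p\sum_{x\in\mathbb Z^3}(1+|x|)^{2p}\,\mathbb E\,Q(x,y)<\infty .$$
Covering $K$ by finitely many unit balls and $I$ by finitely many intervals $J$ proves the first assertion of (c).

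For the wave equation, each of $u$, $u_t$ and $Hu$ has the form
$$f(H)1_I(H)u_0+g(H)1_I(H)u_1,$$
with $f$ and $g$ bounded on $I$ uniformly in $t$. Caccioppoli's inequality gives
$$\int_{B(x,1)}\sigma|\nabla u|^2\le C\big(\|u\|^2_{B(x,2)}+\|Hu\|^2_{B(x,2)}\big).$$
Multiplying by $(1+|x|)^p$ and summing over $x\in\mathbb Z^3$, we see that the second assertion follows from the first.

**Pure point spectrum.** By Rellich's theorem, $1_{B(0,R)}(H+1)^{-1}$ is compact. The RAGE theorem [23, §5.2] then says that a vector $\phi$ belongs to the pure point subspace if
$$\lim_{R\to\infty}\sup_t\|1_{\{|x|>R\}}e^{-itH}\phi\|=0 .$$
By (c), almost surely this holds for all $\phi=1_I(H)\phi_0$ with $\phi_0$ compactly supported. These vectors are dense in the range of $1_I(H)$. This completes the proof of (a).

**Proof of (b).** The series $\sum_kL_k^9L_k^{-50-k}$ converges. By the Borel–Cantelli lemma, the following holds almost surely. For every $x_0\in\mathbb Z^3$ and all sufficiently large $k$, none of the events $\mathcal B_k(x_0,w)$ with $3L_k<|w-x_0|\le L_k^3$ occurs.

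Let $u$ be a normalized eigenfunction with eigenvalue $E\in J$. We may take it real. Choose $x_0\in\mathbb Z^3$ with $\|u\|_{B(x_0,1)}>0$. For large $k$, the ball $B(x_0,L_k)$ cannot be $(E,\gamma_k)$-good. So $B(w,L_k)$ is good for every lattice point $w$ in the annulus above. Covering $B(w,L_k)$ by unit balls gives
$$\|u\|_{B(w,1)}\le CL_k^3e^{-\gamma L_k}\max_{w'\in\mathbb Z^3,\ |w'-w|\le L_k+1}\|u\|_{B(w',1)}.\tag{7.1}$$

Let $y\in\mathbb Z^3$, put $D=|y-x_0|$, and choose $k$ with $L_{k+1}\le D<L_{k+2}$. Starting from $y$, we can iterate (7.1) $\lfloor(D-4L_k)/(L_k+1)\rfloor$ times without leaving the annulus. Since $L_k/D\to0$,
$$\limsup_{|y|\to\infty}\frac{\log\|u\|_{B(y,1)}}{|y|}\le-\gamma .$$

Local boundedness of weak solutions [14, Theorem 8.17] gives $\sup_{B(y,1)}|u|\le C\|u\|_{B(y,2)}$. So the same rate holds pointwise. On $J$ we have
$$\gamma=(1-\eta/2)\kappa_0>(1-\eta)\kappa(E),$$
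because $\kappa(E)=\kappa_0+o(1)$ and $\kappa_0\ge\sqrt\eta$. The product $\kappa(E)|x|$ does not depend on the unit of length, so (b) follows. $\blacksquare$
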